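\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{ps}{Remark}[section]

\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dH}{\mathbb H}
\newcommand{\SLR}{SL(2,\dR)}
\newcommand{\psl}{PSL(2,\dR)}
\newcommand{\OS}{\mathcal O_S}
\newcommand{\cA}{\mathcal A}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\vol}{vol}

\title{Integral representations of a closed surface group into $\psl$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda\subset\psl$ be the projection of an irreducible lattice in a product $\psl\times G'$. We prove that $\Lambda$ contains cocompact Fuchsian groups, and that these are dense in the Teichm\"uller space of genus $g$ for all $g$ in an arithmetic progression. For $PSL(2,\dZ[1/p])$ and for Hilbert modular groups we show more: in every genus $g\geq2$, representations with values in $\Lambda$ are dense in every component of even Euler class. We deduce that every quaternion algebra split at a real place, except $M_2(\dQ)$, is the invariant quaternion algebra of a closed hyperbolic surface with integral traces.
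\end{abstract}

\maketitle

\section{Introduction}

For $g\geq 2$, write $\Gamma_g$ for the fundamental group of the closed oriented surface $\Sigma_g$ of genus $g$, and put $R_g=\Hom(\Gamma_g,\psl)$. The Euler class $e:R_g\to\dZ$ satisfies the Milnor--Wood inequality $|e|\leq 2g-2$. By Goldman's theorem \cite{Goldman}, its level sets are the connected components of $R_g$, and the two extreme ones consist of the Fuchsian (discrete and faithful) representations. A representation lifts to $\SLR$ exactly when its Euler class is even.

Given a subgroup $\Lambda\subset\psl$, one may ask which components contain representations with values in $\Lambda$, and how these are distributed. Funar and Wolff \cite{FW} studied the case where $\Lambda$ is discrete. They determined the Euler classes that occur when the genus is allowed to vary, and bounded the genus needed. They showed that discrete representations are nowhere dense when $0<|e|<2g-2$. They also observed that $PSL(2,\dZ)$ gives only the Euler class zero, while $PSL(2,\dZ[1/2])$ gives all of them, by work of Magnus \cite{Magnus}.

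At the other extreme, Takeuchi \cite{Takeuchi} proved that subgroups of $PSL(2,\dQ)$ are dense in Teichm\"uller space. Audibert and Zshornack \cite{AZ} have a similar result for Hitchin components. Jeon \cite{Jeon} realized every real number field and every possible quaternion algebra by a hyperbolic structure on $\Sigma_g$. These results place no restriction on denominators. Cosac and D\'oria \cite{CD} constructed surfaces of any given genus with integral traces, over infinitely many fields which one does not get to choose.

Here we fix the ring of coefficients in advance. Let $K$ be a number field with a real place $v$, and let $S$ be a finite set of places containing the archimedean ones. We regard the ring $\OS$ of $S$-integers as a subring of $\dR$ by means of $v$.

\begin{theo}\label{t:split}
Assume that
\begin{equation}\tag{$*$}
\text{some unit of $\OS$ is a non-square in $K_s$, for some $s\in S\setminus\{v\}$.}
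\end{equation}
Then for all $g\geq 2$ and all even $k$ with $|k|\leq 2g-2$, representations with values in $PSL(2,\OS)$ are dense in $e^{-1}(k)$.
\end{theo}

Condition $(*)$ holds for $\dZ[1/n]$, $n\geq2$, and whenever $K$ has a second real place. Thus every closed hyperbolic surface is a limit of surfaces of the same genus defined over $\dZ[1/p]$, for any given prime $p$, or over $\dZ[\sqrt2]$. Neither $(*)$ nor the parity of $k$ can be omitted (remarks \ref{r:odd} and \ref{r:star}).

These groups are lattices in products. Let $G'$ be a non-trivial finite product of non-compact simple algebraic groups over local fields of characteristic zero. Our second result concerns all lattices of this kind.

\begin{theo}\label{t:all}
Let $\Lambda\subset\psl$ be the projection of an irreducible lattice in $\psl\times G'$. There is an integer $m\geq1$ such that, for all $g\geq2$ and all multiples $k$ of $2m$ with $|k|\leq 2g-2$, representations with values in $\Lambda$ are dense in $e^{-1}(k)$. In particular $\Lambda$ contains cocompact Fuchsian groups, and they are dense in Teichm\"uller space whenever $g\equiv1\pmod m$.
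\end{theo}

So every irreducible uniform lattice in $\psl^n$ contains a closed surface group. Surface subgroups of uniform lattices were constructed by Kahn and Markovic \cite{KM1} for $PSL(2,\mathbb C)$, by Hamenst\"adt \cite{Ham} for most groups of rank one, and by Kahn, Labourie and Mozes \cite{KLM} for many groups of higher rank; see also \cite{PSLn}. The first three constructions use a symmetry which rotates a pair of pants about its cuff. There is no such symmetry in $\psl^n$, and as far as we know this case was open. We do not estimate $m$ in general.

For uniform lattices the existence statement comes from the following one. The group $\cA^1$ is defined in section 2.

\begin{theo}\label{t:pants}
Let $\cA$ be an $\OS$-order in a quaternion division algebra over $K$ which splits at $v$ and at another place of $S$. Every hyperbolic pair of pants with geodesic boundary and holonomy in $\cA^1$ embeds in a closed hyperbolic surface with holonomy in $\cA^1$.
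\end{theo}

Finally, we obtain an integral version of Jeon's theorem, in which the genus depends on the algebra.

\begin{cor}\label{c:fields}
Let $K\subset\dR$ be a number field, and let $A\neq M_2(\dQ)$ be a quaternion algebra over $K$ with $A\otimes_K\dR\cong M_2(\dR)$. There is a closed hyperbolic surface with invariant trace field $K$, with invariant quaternion algebra $A$, and all of whose traces are algebraic integers.
\end{cor}

Section 3 shows that one Fuchsian representation produces a dense set of representations. It combines bending by units, as in \cite{LT}, with the use of twist flows made in \cite{GX,AZ}. Section 4 constructs a Fuchsian group of genus two in $SL(2,\OS)$. It uses Penner's coordinates \cite{Penner} and an auxiliary prime, a device familiar from \cite{Vas}. Section 5 proves theorem \ref{t:pants}. The identities used there are modelled on the good pants homology of Kahn and Markovic \cite{KM2}, but we work with the dual linear programming problem, which avoids any explicit correction of boundaries.

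\section{Arithmetic subgroups of $\psl$ and pairs of pants}

\subsection{Arithmetic subgroups}{\ }

Let $A$ be a quaternion algebra over $K$ which splits at $v$ and at some other place of $S$. Let $\cA$ be an $\OS$-order in $A$, and $\cA^1$ its group of elements of norm one. Then $\cA^1$ is a lattice in
$$\bG=\prod_{s\in S}A_s^1=\SLR\times\bG'.$$
It is uniform if $A$ is a division algebra. Otherwise it is commensurable with $SL(2,\OS)$. Its projection to $\SLR$ is injective, with dense image. By Margulis' arithmeticity theorem \cite{Margulis}, every group $\Lambda$ as in theorem \ref{t:all} is commensurable, up to conjugation, with the image of some $\cA^1$ in $\psl$.

The words hyperbolic, Fuchsian and dense refer to the place $v$. We say that $\gamma\in\cA^1$ is \emph{hyperbolic at} $w\in S$ if it has an eigenvalue in $K_w$ whose absolute value is not $1$.

\subsection{The Euler class of a pair of pants}{\ }

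Identify $\partial\dH^2$ with $\dR/\dZ$. A lift $\tilde\gamma$ to $\dR$ of a hyperbolic element has an integer translation number $\rot(\tilde\gamma)$. Let $g_1,g_2,g_3\in\psl$, with indices taken modulo $3$, and suppose that the three elements $g_ig_{i+1}^{-1}$ are hyperbolic. Their product is $1$, so they are the cuffs of a representation of a pair of pants. Its relative Euler class is, up to a fixed sign,
$$\varepsilon(g_1,g_2,g_3)=\sum_i\rot(\tilde g_i\tilde g_{i+1}^{-1}),$$
which does not depend on the lifts. By \cite{Goldman}, we have $|\varepsilon|\leq1$, with equality exactly for holonomies of hyperbolic pairs of pants. Moreover relative Euler classes add up under gluing.

Fix $o\in\dH^2$. Put $d(g)=\mathrm{dist}(o,go)$, let $\xi(g)$ be the endpoint of the ray from $o$ through $go$, and put $\eta(g)=\xi(g^{-1})$. We call $(\xi(g),\eta(g))$ the \emph{position} of $g$. A tuple of positions is \emph{generic} if its $\xi$-coordinates are distinct and its $\eta$-coordinates are distinct.

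\begin{lem}\label{l:euler}
The following statements hold when the elements involved have large enough $d$, locally uniformly in their positions.
\begin{enumerate}
\item If $(g,h)$ has generic position, then $gh^{-1}$ is hyperbolic, of translation length $d(g)+d(h)+O(1)$.
\item If $(g_1,g_2,g_3)$ has generic position, and the cyclic orders of the $\xi(g_i)$ and of the $\eta(g_i)$ are opposite, then $\varepsilon(g_1,g_2,g_3)=\pm1$. The sign is determined by the first cyclic order and changes with it.
\item Fix a hyperbolic element $a$. Then $\varepsilon(ag,g,h)=1$ on a non-empty open set of positions of $(g,h)$, and $\varepsilon(ag,g,h)=-1$ on another one.
\end{enumerate}
\end{lem}

\begin{proof}
The axis of $gh^{-1}$ stays close to a broken geodesic whose segments have lengths $d(g)$ and $d(h)$ and whose angles are bounded away from zero. This gives (1).

Choose real lifts $\tilde\xi(g)$, $\tilde\eta(g)$, and lift $g$ so that $\tilde g(x)$ is close to $\tilde\xi(g)+\lfloor x-\tilde\eta(g)\rfloor$ for $x$ away from $\tilde\eta(g)+\dZ$. Do the same for $h$. Following the point $\tilde\xi(g)$ under $\tilde g\tilde h^{-1}$, we find
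$$\rot(\tilde g\tilde h^{-1})=\lfloor\tilde\xi(g)-\tilde\xi(h)\rfloor-\lfloor\tilde\eta(g)-\tilde\eta(h)\rfloor .$$
For three distinct points of the circle, $\sum_i\lfloor\tilde\xi_i-\tilde\xi_{i+1}\rfloor$ equals $-2$ or $-1$ according to their cyclic order. This gives (2).

Let $\tilde a$ be the lift of $a$ with fixed points. The position of $ag$ is close to $(a\xi(g),\eta(g))$, so for generic positions
$$\varepsilon(ag,g,h)=\lfloor\tilde\xi(g)-\tilde\xi(h)\rfloor-\lfloor\tilde a\tilde\xi(g)-\tilde\xi(h)\rfloor .$$
Take $\tilde\xi(h)$ between $\tilde\xi(g)$ and $\tilde a\tilde\xi(g)$. Since $\tilde a$ moves some points to the left and others to the right, both signs occur.
\end{proof}

\section{Density of integral representations}

In this section $\Lambda$ is a subgroup of finite index in $\cA^1$ which contains $-1$.

\begin{prop}\label{p:dense}
Suppose that there is a Fuchsian representation $\sigma:\Gamma_h\to\Lambda$ under which some non-separating simple closed curve is hyperbolic at a place $w\in S\setminus\{v\}$. Then for all $g\geq2$ and all multiples $k$ of $2h-2$ with $|k|\leq2g-2$, the image of $\Hom(\Gamma_g,\Lambda)$ is dense in $e^{-1}(k)$.
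\end{prop}

We fix $w$, and call $\gamma\in\Lambda$ \emph{admissible} if it is hyperbolic at $w$ and $K[\gamma]$ is a field. After some preliminaries, we deduce the proposition from two lemmas, which are proved last.

\subsection{Preliminaries}{\ }

Let $c$ be a non-separating simple closed curve. Choose standard generators $a_1,b_1,\ldots,a_g,b_g$ of $\Gamma_g$ such that $a_1$ represents $c$. If $\rho\in\Hom(\Gamma_g,\SLR)$ and $u$ commutes with $\rho(c)=\rho(a_1)$, the \emph{twist} $\rho_u$ is obtained by replacing $\rho(b_1)$ with $\rho(b_1)u$. It preserves the conjugacy classes of the images of $c$ and of the curves disjoint from $c$. If a curve $c'$ meets $c$ once, then $\tr\rho_u(c')=\tr(\delta u)$, where $\delta$ is a conjugate of $\rho(c')^{\pm1}$ independent of $u$.

The choice $u=\rho(c)$ gives the Dehn twist. The one-parameter group generated by the traceless part of $\rho(c)$ gives the \emph{twist flow}, which projects to the Hamiltonian flow of $\tr\rho(c)$ on the character variety \cite{Gold86}.

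The ring of the character variety is generated by the traces of simple closed curves which are products of at most three distinct generators or their inverses \cite{GX}. These curves are non-zero in homology, hence non-separating. At a Zariski dense representation the character variety is smooth and symplectic. So the twist flows along non-separating curves, together with conjugation, span the tangent space of $\Hom(\Gamma_g,\SLR)$ at such a point.

\subsection{Proof of proposition \ref{p:dense}}

\begin{lem}\label{l:twist}
Let $\rho\in\Hom(\Gamma_g,\Lambda)$, with $\rho(c)$ admissible. Let $\mathcal F$ be a finite set of curves which meet $c$ once and whose images have non-zero trace. Then every $t\in\SLR$ commuting with $\rho(c)$ is a limit of elements $u\in\Lambda$ which commute with $\rho(c)$ and make $\rho_u(c')$ admissible for all $c'\in\mathcal F$.
\end{lem}

\begin{lem}\label{l:closure}
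Let $\rho\in\Hom(\Gamma_g,\Lambda)$ be Zariski dense in $\SLR$. Suppose that no element of its image has trace zero, and that some non-separating simple closed curve has admissible image. Then the closure of $\Hom(\Gamma_g,\Lambda)$ in $R_g$ contains the connected component of $\rho$ in the set of Zariski dense representations.
\end{lem}

We first find an admissible curve for $\sigma$. Let $c$ be the curve given in the proposition. If $K[\sigma(c)]$ is not a field, diagonalize $\sigma(c)$ over $K$, with eigenvalues $t^{\pm1}$. Let $c'$ meet $c$ once, and let $\alpha,\beta$ be the diagonal entries of $\sigma(c')$. Since $\sigma$ is Fuchsian, $\sigma(c')$ maps no fixed point of $\sigma(c)$ to a fixed point, so $\alpha\beta\neq0,1$.

The Dehn twists of $c'$ along $c$ have traces $\alpha t^n+\beta t^{-n}$, and are hyperbolic at $w$ for large $n$. If such an element has its eigenvalues in $K$, then $(\alpha X^2+\beta)^2-4X^2$ is a square in $K$ at $X=t^n$. This quartic has distinct roots. By Siegel's theorem on integral points, this happens for only finitely many $n$. So some non-separating simple closed curve is admissible for $\sigma$.

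Now let $k=j(2h-2)$ with $j\geq1$. Restrict $\sigma$ to a cover of degree $j$. A lift of the admissible curve is again non-separating and admissible. Compose with a map from $\Sigma_g$ to this cover which collapses handles away from that curve. The resulting representation satisfies the hypotheses of lemma \ref{l:closure}, since its image is a cocompact surface group. After reversing the orientation if necessary, it has any chosen one of the Euler classes $\pm k$. For $k\neq0$ the set $e^{-1}(k)$ is connected and consists of Zariski dense representations, so we are done.

The Zariski dense representations are dense in $e^{-1}(0)$, because the faithful ones are \cite{DBK}. By \cite{MW}, they form a connected set if $g\geq3$. If $g=2$ they form two components, distinguished by the sign of $\tr[\rho(a_1),\rho(b_1)]-2$ where it is non-zero. Send $(a_1,b_1,a_2,b_2)$ to $(a,b,b,a)$ and the other generators to $1$, where $a,b\in\sigma(\Gamma_h)$ do not commute and $a$ is admissible. The axis of $b$ may be chosen to cross that of $a$ or not, which gives both signs. Lemma \ref{l:closure} applies again. \qed

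\subsection{Proof of lemma \ref{l:twist}}{\ }

Let $L=K[\rho(c)]$ and $Z=\Lambda\cap L$. As $L$ is a field, Dirichlet's unit theorem says that $Z$ is cocompact in the product $\prod_{s\in S}L_s^1$ of the groups of elements of norm one. The factor $L_w^1$ is not compact. So $Z$ contains a sequence which is bounded at all places of $S$ other than $w$ and tends to infinity at $w$. Passing to quotients of its terms, we obtain such a sequence $u_n$ which moreover tends to $1$ at $v$.

In particular $Z$ is not discrete in $L_v^1$, which is the centralizer of $\rho(c)$ in $\SLR$. This group has dimension one, is connected modulo $\pm1$, and $-1\in Z$. Hence $Z$ is dense in it. Choose $u\in Z$ close to $t$, and consider the twists by $uu_n$.

Let $c'\in\mathcal F$, let $\delta$ be as above, and let $\alpha$ be the orthogonal projection of $\delta$ to $L$ for the trace form. Then $\alpha\neq0$, since $\tr\delta\neq0$, and
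$$\tr(\delta uu_n)=\mathrm{Tr}_{L/K}(\alpha uu_n).$$
Both components of $\alpha u$ in $L_w=K_w\times K_w$ are non-zero. So this trace tends to infinity at $w$, and it is bounded at the other places of $S$. Thus $\delta uu_n$ is hyperbolic at $w$ for large $n$.

If its eigenvalues were in $K$, they would be units of $\OS$, mutually inverse, and bounded at all places of $S$ but $w$. The product formula would then bound them at $w$. So $\delta uu_n$ is admissible for large $n$. \qed

\subsection{Proof of lemma \ref{l:closure}}{\ }

Choose a finite set $\mathcal F$ of non-separating simple closed curves whose Dehn twists generate the mapping class group, which meet pairwise at most once, and whose union is connected \cite{FM}. We may assume that $\mathcal F$ contains the given admissible curve. Let $\mathcal P$ be the set of representations into $\Lambda$ under which all the curves of $\mathcal F$ are admissible, and let $\mathcal C$ be its closure in $\Hom(\Gamma_g,\SLR)$.

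By lemma \ref{l:twist}, an arbitrarily small twist along an admissible curve of $\mathcal F$ makes all its neighbours in $\mathcal F$ admissible. It leaves the other curves unchanged and keeps the traces of all curves of $\mathcal F$ non-zero. As the union of the curves is connected, finitely many such twists lead from $\rho$ to $\mathcal P$. Thus $\rho\in\mathcal C$.

Admissible elements have non-zero trace. So by lemma \ref{l:twist} again, every twist of a point of $\mathcal P$ along a curve of $\mathcal F$ lies in $\mathcal C$. By continuity, $\mathcal C$ is invariant under the twist flows and the Dehn twists along these curves. It is invariant under conjugation, because $\Lambda$ is dense in $\SLR$. Hence it is invariant under the mapping class group, and therefore under the twist flows along all non-separating curves.

These flows and conjugation have open orbits on the set of Zariski dense representations. So $\mathcal C$ meets that set in a union of connected components. Since $\Hom(\Gamma_g,\SLR)$ is a covering of a union of components of $R_g$, the lemma follows. \qed

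\section{Fuchsian groups in non-uniform lattices}

\subsection{A gluing criterion}{\ }

Here $A=M_2(K)$, and positive means positive at $v$. Fix a positive unit $t\neq1$ of $\OS$, and put $N=t^2-1$. Let $Y$ be the oriented surface of genus $g-1$ with two punctures $P$ and $Q$. Let $c_P,c_Q$ be the peripheral loops, oriented as boundary curves. Choose a homomorphism $\chi:\pi_1(Y)\to t^{\dZ}$ with $\chi(c_P)=t$ and $\chi(c_Q)=t^{-1}$.

Tile $Y$ by ideal triangles and quadrilaterals, and choose a diagonal in each quadrilateral. This gives an ideal triangulation of the universal cover. Let $\lambda$ be a function on its edges, with positive values in $K$, such that
$$\lambda(\gamma\cdot xy)=\chi(\gamma)^{-2}\lambda(xy)\qquad\text{for all }\gamma\in\pi_1(Y).$$
Its values can be prescribed freely on one edge of each orbit.

Proceeding from triangle to triangle, attach to each ideal vertex $x$ a vector $V_x\in K^2$, defined up to sign. We require that $|\det(V_x,V_y)|=\lambda(xy)$ on the edges, and that the lines $\dR V_x$ have the same cyclic order as the vertices. This family is unique up to $SL(2,K)$. The family $\chi(\gamma)V_{\gamma x}$ has the same properties. So there is a representation $\rho:\pi_1(Y)\to PSL(2,K)$ with
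$$\rho(\gamma)V_x=\pm\chi(\gamma)V_{\gamma x}.$$
The lines $\dR V_x$ span ideal triangles in $\dH^2$ with disjoint interiors. Thus $\rho$ is the holonomy of a hyperbolic structure on $Y$, whose completion has two geodesic boundary components.

Put $\lambda(xy)=|\det(V_x,V_y)|$ for all pairs of vertices. In a quadrilateral, the product of the two diagonals is the sum of the products of opposite sides (Ptolemy's relation). The \emph{weight} of a corner of a tile, with vertex $x$ and sides $xy$ and $xy'$, is $\lambda(yy')/\lambda(xy)\lambda(xy')$. Deck transformations multiply weights by powers of $t^2$, which are $1$ modulo $N$.

\begin{lem}\label{l:glue}
Suppose that $\lambda$ takes unit values on the sides of the tiles, and values in $\OS$ on both diagonals of each quadrilateral. Suppose also that the weights of all the corners of $Y$ add up to $0$ modulo $N$. Then there is a Fuchsian representation $\Gamma_g\to SL(2,\OS)$ which sends a non-separating simple closed curve to an element with eigenvalue $\pm t$.
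\end{lem}

\begin{proof}
Normalize so that the two vectors of one side form a basis of $\OS^2$. If one side of a tile gives a basis, then all its vectors lie in $\OS^2$ by Cramer's rule, and all its sides give bases. By induction this holds for all tiles. Hence $\rho$ takes values in $PSL(2,\OS)$.

Let $x$ be the vertex fixed by $c_P$. Let $y_j$, $j\in\dZ$, be its successive neighbours along sides of tiles, with $c_Py_0=y_n$. Let $W_j$ be the multiple of $V_{y_j}$ with $\det(V_x,W_j)=1$. Then $W_{j+1}-W_j=\pm h_jV_x$, where $h_j$ is the weight of the corresponding corner. The sign depends only on the orientation conventions, and we may assume it is $+$ at both punctures.

Put $H_P=h_0+\cdots+h_{n-1}$. For one of the two matrices representing $\rho(c_P)$, we have $V_x\mapsto tV_x$ and $W_0\mapsto t^{-1}W_n$. Arguing in the same way at $Q$, we see that $\rho(c_P)$ and $\rho(c_Q)^{-1}$ are conjugate in $PSL(2,\OS)$ to
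$$\begin{pmatrix}t&t^{-1}H_P\\0&t^{-1}\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}t&-tH_Q\\0&t^{-1}\end{pmatrix}.$$
Conjugation by an upper unipotent matrix over $\OS$ changes the upper right entry by an arbitrary multiple of $N$. Since $H_P+H_Q\equiv0$ and $t^2\equiv1$ modulo $N$, the two matrices are conjugate in $SL(2,\OS)$.

We can therefore glue the two boundary components, and obtain a representation $\Gamma_g\to PSL(2,\OS)$ of Euler class $\pm(2g-2)$. It is Fuchsian, and it lifts to $SL(2,\OS)$ because its Euler class is even.
\end{proof}

\begin{cor}\label{c:large}
The conclusion of lemma \ref{l:glue} holds whenever $g-1\in N\OS$.
\end{cor}

\begin{proof}
Tile $Y$ by $4g-4$ triangles, and let all the values of $\lambda$ be powers of $t^2$. The sum of the weights is $12(g-1)$ modulo $N$.
\end{proof}

\subsection{An auxiliary prime}{\ }

To reach genus two we need a positive number which behaves like $-1$ modulo $N$.

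\begin{lem}\label{l:prime}
Under condition $(*)$, there are a positive unit $u$ and a positive element $\pi$ of $\OS$ such that $\pi\equiv-1\pmod N$ and $\pi$ divides $1+u$.
\end{lem}

\begin{proof}
Consider the group of fractional ideals of $\OS$ prime to $N$, modulo the principal ideals generated by positive elements congruent to $1$ modulo $N$. By class field theory it is the Galois group of an abelian extension $H/K$ in which all places of $S\setminus\{v\}$ split completely. Let $\tau_0\in\mathrm{Gal}(H/K)$ correspond to the ideals generated by positive elements congruent to $-1$. A prime with Frobenius element $\tau_0$ has such a generator $\pi$.

It suffices to find such a prime modulo which some positive unit $u_0$ has even order, for then a power $u$ of $u_0$ is congruent to $-1$.
\begin{enumerate}
\item Suppose that $-1$ is a square at all places of $S\setminus\{v\}$. By $(*)$, some positive unit $u_0$ is a non-square at one of them, so $\sqrt{u_0}\notin H$. Extend $\tau_0$ to an automorphism which moves $\sqrt{u_0}$. Chebotarev's theorem gives a prime with this Frobenius element. Modulo this prime $u_0$ is not a square, so it has even order.
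\item Otherwise $i=\sqrt{-1}\notin H$. Let $u_0$ be a positive unit which is not a square in $K$. The field generated over $K$ by its positive fourth root has degree $4$ and a real place, so it is not normal. Hence it is not contained in the abelian extension $H(i)$. So $\tau_0$ extends to an automorphism which fixes $i$ and moves $u_0^{1/4}$. It then moves all four roots. Modulo a prime with this Frobenius element $u_0$ is not a fourth power, so it has even order.\qedhere
\end{enumerate}
\end{proof}

\subsection{Existence of Fuchsian groups of genus two}{\ }

We now prove theorem \ref{t:split}. Take $g=2$, and identify $Y$ with the quotient of $\dR^2\setminus\dZ^2$ by the translations $(1,1)$ and $(1,-1)$. It is tiled by two squares, one black and one white. There are four sides, and each of them belongs once to each square.

On a lift of the black square, give the sides the values $u,1,1,1$, and the chosen diagonal the value $\pi$. The other diagonal has the value $(1+u)/\pi\in\OS$. On a lift of the white square, give the chosen diagonal the value $1$. Its sides are units congruent to $u,1,1,1$ modulo $N$. So its other diagonal lies in $\OS$ and is congruent to $1+u$.

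In each square, a diagonal is opposite to two corners, and exactly one of these is adjacent to the side $u$. The sum of all the weights is therefore congruent to
$$(1+u^{-1})\Big(\pi+\frac{1+u}{\pi}+1+(1+u)\Big),$$
which is $0$ modulo $N$ because $\pi\equiv-1$. Lemma \ref{l:glue} gives a Fuchsian representation of $\Gamma_2$ in $SL(2,\OS)$. By the product formula, $|t|_w\neq1$ for some $w\in S\setminus\{v\}$. Proposition \ref{p:dense}, with $h=2$, completes the proof. \qed

For instance, over $\dZ[1/3]$ one can take $t=3$, $N=8$, $\pi=7$ and $u=27$.

\begin{ps}\label{r:odd}
The element $-1$ is non-trivial in the abelianization of $SL(2,\dZ/4\dZ)$. So for odd $n$ no representation into $PSL(2,\dZ[1/n])$ has odd Euler class, by the criterion of \cite[section 5]{FW}. For these rings theorem \ref{t:split} describes the closure of the set of integral representations completely.
\end{ps}

\begin{ps}\label{r:star}
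Let $K$ be a cubic field with one real place in which $2$ splits completely, such as the field of discriminant $-503$, and let $S$ consist of the archimedean places. For $\rho:\Gamma_g\to SL(2,\OS)$, consider the obstructions to lifting $\rho$ to the metaplectic double covers at the various places. Their product is $1$. The one at $v$ is $(-1)^{e(\rho)/2}$. They are trivial at the complex place and at the odd places, where the cover splits over the relevant group. They are trivial above $2$ as well, because the multiplier of Dedekind's $\eta$ function gives a character of the cover of $SL(2,\dZ_2)$ which is non-trivial on the kernel. So $4$ divides $e(\rho)$, and $SL(2,\OS)$ contains no closed Fuchsian surface group of even genus.
\end{ps}

\section{Fuchsian groups in uniform lattices}

In this section we prove theorem \ref{t:pants}. We put $\Lambda=\cA^1$, which is a uniform lattice in $\bG=\SLR\times\bG'$, and normalize Haar measure so that it has covolume one. The component of $g\in\bG$ in $\bG'$ is written $g'$. The functions $d,\xi,\eta,\varepsilon$ are evaluated on the first component.

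\subsection{Counting lattice points}{\ }

Let $I,J$ be arcs of the circle, let $T>0$, and let $\Omega\subset\bG'$ be a product of closed balls of positive radius. These data define a family of \emph{boxes}
$$B_r=\{g\in\bG:\ \xi(g)\in I,\ \eta(g)\in J,\ |d(g)-r|\leq T,\ g'\in\Omega\},$$
whose volume is asymptotic to a positive constant times $|I|\,|J|\,e^r$. There is $\kappa>0$ such that, uniformly in $x,y\in\bG$,
\begin{equation}\label{e:count}
\#\{\lambda\in\Lambda:\ x^{-1}\lambda y\in B_r\}=\vol(B_r)\big(1+O(e^{-\kappa r})\big).
\end{equation}
This is effective counting in sectors \cite{GN}. It applies because $\SLR$ has a spectral gap on the functions of mean zero in $L^2(\Lambda\backslash\bG)$, by strong approximation, the Jacquet--Langlands correspondence and \cite{GJ}. The estimate is uniform because $\Lambda\backslash\bG$ is compact.

Fix an open, symmetric, relatively compact generating set $\Omega_0\ni 1$ of $\bG'$. An element $\gamma\in\Lambda$ has \emph{level} at most $n$ if $\gamma'$ is conjugate in $\bG'$ to an element of $\Omega_0^n$. By cocompactness, there are only finitely many conjugacy classes of hyperbolic elements of bounded level and bounded translation length.

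\begin{lem}\label{l:halve}
For every $n\geq2$ there is a constant $C_n$ with the following property. Let $\gamma\in\Lambda$ be hyperbolic, of level at most $n$ and of length $\ell\geq C_n$. For each choice of sign there is $\mu\in\Lambda$ with $\varepsilon(1,\gamma^{-1},\mu)=\pm1$, such that the two cuffs $\gamma^{-1}\mu^{-1}$ and $\mu$ have level at most $n'=\lceil(n+1)/2\rceil$ and length within $C_n$ of $\ell/2$.
\end{lem}

\begin{proof}
Let $a_\ell$ denote the translation of length $\ell$ along a fixed geodesic through $o$. Choose $x\in\bG$ with $x^{-1}\gamma x=(\pm a_\ell,\omega)$ and $\omega\in\Omega_0^n$, and put $y=x\,(a_{\ell/2},1)$. The map $\lambda\mapsto x^{-1}\lambda y$ preserves $\varepsilon$ and conjugates the cuffs. It sends $1$ to $(a_{\ell/2},1)$ and $\gamma^{-1}$ to $(\pm a_{-\ell/2},\omega^{-1})$.

The closure of $\Omega_0^n$ is compact and lies in $\Omega_0^{n'}\Omega_0^{n'}$. So there is a ball, from a finite list depending only on $n$, whose elements $g'$ satisfy $g'\in\Omega_0^{n'}$ and $g'\omega\in\Omega_0^{n'}$. Take a box with this ball, with small arcs $I,J$ around directions perpendicular to the geodesic, and with a large radius depending only on $n$. By \eqref{e:count} it contains an element $x^{-1}\mu y$. By lemma \ref{l:euler} the cuffs have the required lengths, and a suitable choice of the sides of the geodesic for $I$ and $J$ gives either sign.
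\end{proof}

Let $\mathcal K$ be the finite set of conjugacy classes of hyperbolic elements of level at most $2$ and length at most $4C_2$.

\subsection{The dual problem}{\ }

Let $V$ be the real vector space generated by symbols $[\gamma]$, $\gamma\in\Lambda$, with the relations
$$[\gamma]=[-\gamma]=[\alpha\gamma\alpha^{-1}]=-[\gamma^{-1}]\qquad(\alpha\in\Lambda),$$
and $[\gamma]=0$ if $\gamma$ is not hyperbolic. The \emph{boundary} of a triple $P=(\lambda_1,\lambda_2,\lambda_3)\in\Lambda^3$ is $\partial P=\sum_i[\lambda_i\lambda_{i+1}^{-1}]$. We call $P$ \emph{positive} if $\varepsilon(P)=1$. Reversing a triple changes the signs of $\partial P$ and $\varepsilon(P)$.

\begin{prop}\label{p:cone}
For every positive triple $P_0$, the vector $-\partial P_0$ is a non-negative linear combination of boundaries of positive triples.
\end{prop}

This implies theorem \ref{t:pants}. Indeed, the given pair of pants is represented by a positive triple $P_0$. The coefficients in the proposition can be taken rational. So there is a finite family of positive triples, with repetitions, which contains $P_0$ and has total boundary zero. After doubling the family, we can match its cuffs in pairs so that matched cuffs are inverse to each other, up to sign and conjugation in $\Lambda$. Doubling takes care of the classes which are their own inverses.

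Glue the pairs of pants accordingly, and keep the component containing $P_0$. We get a representation of some $\Gamma_g$ in $\Lambda/\pm1$. It is made of $2g-2$ positive pairs of pants, so its Euler class is $\pm(2g-2)$ and it is Fuchsian.

\smallskip

Suppose from now on that proposition \ref{p:cone} fails for $P_0$. Fix a word metric on $\Lambda$. For each integer $r$, Farkas' lemma gives a linear form $\varphi_r$ on $V$ with $\varphi_r(\partial P_0)>0$ and
\begin{equation}\label{e:pos}
\varphi_r(\partial P)\geq0\quad\text{for all positive $P$ with entries of word length at most $r^2$.}
\end{equation}
Every triple used below at scale $r$ is, up to conjugation of its cuffs, a triple with entries of word length $O(r)$. So \eqref{e:pos} applies to it for large $r$. We write $\varphi_r(\gamma)$ for $\varphi_r([\gamma])$, and $D_r(P)$ for $\varphi_r(\partial P)$.

Let $U\subset V$ be the span of the boundaries of all positive triples, and $V_0$ the span of $\mathcal K$. Write $V_0=(V_0\cap U)\oplus V_1$. Choose positive triples $P_1,\ldots,P_q$ whose boundaries span a space containing $V_0\cap U$. After subtracting from $\varphi_r$ a form which vanishes on $U$, we may assume that $\varphi_r$ vanishes on $V_1$. After rescaling, we may assume for large $r$ that
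\begin{equation}\label{e:norm}
\max_{0\leq j\leq q}D_r(P_j)=1.
\end{equation}
Since all $D_r(P_j)$ are non-negative, $\varphi_r$ is now bounded on $\mathcal K$, uniformly in $r$. We will show that $D_r(P)\to0$ for every fixed positive triple $P$, which contradicts \eqref{e:norm}.

\begin{lem}\label{l:growth}
For fixed $n$, we have $\varphi_r(\gamma)=O(r)$ uniformly over the hyperbolic elements of level at most $n$ and of length between $r$ and $3r$.
\end{lem}

\begin{proof}
Apply \eqref{e:pos} to the two triples of lemma \ref{l:halve}, reversing the negative one. This bounds $\varphi_r(\gamma)$ from below and from above. So $|\varphi_r(\gamma)|$ is at most twice the maximum of $|\varphi_r|$ on the four other cuffs.

Let $M(\ell)$ be the maximum of $|\varphi_r|$ on the hyperbolic elements of level at most $2$ and length at most $\ell$. For $4C_2\leq\ell\leq3r$ we get $M(\ell)\leq2M(\ell/2+C_2)$. As $M(4C_2)$ is bounded, $M(3r)=O(r)$. In general $n'<n$ for $n\geq3$, so a bounded number of applications of lemma \ref{l:halve} brings the level down to $2$. For large $r$ the lengths stay above the required constants during these steps.
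\end{proof}

\subsection{Long pairs of pants have small boundary on average}{\ }

A \emph{window} is a family of sets $W_r=\{\lambda\in\Lambda:|d(\lambda)-r|\leq T,\ \lambda'\in\Omega\}$, with $T$ and $\Omega$ fixed. Let $F_r$ be real functions on $\Lambda^n$, and let $O$ be a set of $n$-tuples of positions. We write $F\approx0$ on $O$ if, for every window and every $\theta>0$, only $o(e^{nr})$ tuples in $W_r^n$ have position in $O$ and satisfy $|F_r|>\theta$. The following facts are immediate from \eqref{e:count}.
\begin{enumerate}
\item[(a)] If $F\approx0$ near every generic tuple of positions, then $F\approx0$ everywhere.
\item[(b)] If $F\approx0$ on a product of non-empty open sets, and $F$ does not depend on one of the variables, that variable can be dropped.
\item[(c)] The property of being $\approx0$ everywhere is preserved when a variable $\lambda$ is replaced by $a\lambda$, for a fixed $a\in\Lambda$. Replacing $\lambda$ by $\lambda^{-1}$ exchanges the two coordinates of its position.
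\end{enumerate}

\begin{lem}\label{l:average}
We have $D\approx0$ near every generic triple of positions whose two cyclic orders are opposite.
\end{lem}

\begin{proof}
Take three boxes $B_1,B_2,B_3$ of radius $r$, with small arcs around the given positions and with the same $T$ and $\Omega$. Let $\mathcal D$ be a relatively compact fundamental domain for $\Lambda$ in $\bG$ which contains a neighbourhood of $1$. Consider
$$E=\int_{\mathcal D}\int_{\mathcal D}\ \sum_{x^{-1}\lambda_iy\in B_i}D_r(\lambda_1,\lambda_2,\lambda_3)\,dx\,dy .$$
By lemma \ref{l:euler} and \eqref{e:pos}, all the terms have the same sign for large $r$. We claim that $E=O(re^{3r-\kappa r})$.

It suffices to treat the contribution of $\varphi_r(\lambda_1\lambda_2^{-1})$, which is $O(r)$ by lemma \ref{l:growth}. Sum first over $\lambda_3$ using \eqref{e:count}, then put $\gamma=\lambda_1\lambda_2^{-1}$ and unfold the integral in $y$. Up to an error $O(re^{3r-\kappa r})$, the contribution is $\vol(B_3)$ times
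$$\int_{\mathcal D}\sum_{\gamma\in\Lambda}\varphi_r(\gamma)f(x^{-1}\gamma x)\,dx,\qquad\text{where}\quad f(g)=\vol(B_2\cap g^{-1}B_1).$$
Denote centralizers by subscripts. The conjugacy class of $\gamma$ enters this expression with the coefficient
$$\vol(\Lambda_\gamma\backslash\bG_\gamma)\int_{\bG_\gamma\backslash\bG}f(x^{-1}\gamma x)\,dx .$$

This coefficient is the same for $\gamma$ and $\gamma^{-1}$. Indeed, the integral is the product of an orbital integral on $\SLR$ and one on $\bG'$. The first is unchanged, because a hyperbolic element is conjugate to its inverse in $\SLR$, by an element which preserves the Haar measure of its centralizer. The second is unchanged because the function $g'\mapsto\vol(\Omega\cap g'^{-1}\Omega)$ is invariant under inversion. Since $\varphi_r(\gamma^{-1})=-\varphi_r(\gamma)$, the main term vanishes. This proves the claim.

Now restrict $x$ and $y$ to a small neighbourhood of $1$. We find that the sum of $|D_r|$ over the triples of lattice points in slightly smaller boxes is $o(e^{3r})$. As $T$ and $\Omega$ are arbitrary, the lemma follows.
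\end{proof}

\begin{lem}\label{l:all}
We have $D\approx0$ everywhere.
\end{lem}

\begin{proof}
By (a) and by reversal, it remains to treat the set $O$ of generic triples of positions for which both cyclic orders are positive. This set is connected. Let $(p_1,p_2,p_3)\in O$. Obtain $p$ from $p_1$ by slightly decreasing $\xi$ and slightly increasing $\eta$. Then $(p_1,p_2,p)$ and $(p_1,p_3,p)$ both have opposite cyclic orders. We have the identity
$$D(\lambda_1,\lambda_2,\lambda_3)-D(\nu,\lambda_2,\lambda_3)=D(\lambda_1,\lambda_2,\nu)-D(\lambda_1,\lambda_3,\nu).$$
By lemma \ref{l:average}, it is $\approx0$ for $\lambda_i$ near $p_i$ and $\nu$ near $p$. Apply this to two elements $\lambda_1,\mu_1$ near $p_1$, and drop $\nu$ by (b). We get $D(\lambda_1,\lambda_2,\lambda_3)\approx D(\mu_1,\lambda_2,\lambda_3)$.

The same holds for the other two variables. So, as functions of six variables,
$$D(\lambda_1,\lambda_2,\lambda_3)\approx D(\mu_1,\mu_2,\mu_3)$$
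when both triples lie in a small neighbourhood of the same point of $O$. By (b) and the connectedness of $O$, this relation holds near every point of $O\times O$.

Exchanging $\xi$ and $\eta$ preserves $O$. On the other hand $\mu_i^{-1}\mu_{i+1}$ is conjugate to the inverse of $\mu_i\mu_{i+1}^{-1}$, so
$$D(\mu_1^{-1},\mu_2^{-1},\mu_3^{-1})=-D(\mu_1,\mu_2,\mu_3).$$
Thus $D(\lambda_1,\lambda_2,\lambda_3)$ is $\approx$ to both $D(\mu_1,\mu_2,\mu_3)$ and its opposite. Hence $D\approx0$ near every point of $O$.
\end{proof}

\subsection{Proof of proposition \ref{p:cone}}{\ }

For a fixed $a\in\Lambda$, put
$$\Delta_a(\lambda,\mu)=\varphi_r(a\lambda\mu^{-1})-\varphi_r(\lambda\mu^{-1}).$$
Since $a\lambda\mu^{-1}$ is conjugate to $\lambda(a^{-1}\mu)^{-1}$, we have
\begin{align*}
\Delta_a(\lambda,\mu)-\Delta_a(\lambda,\nu)&=D(a\lambda,\mu,\nu)-D(\lambda,\mu,\nu),\\
\Delta_a(\lambda,\mu)-\Delta_a(\nu,\mu)&=D(\lambda,a^{-1}\mu,\nu)-D(\lambda,\mu,\nu).
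\end{align*}
By lemma \ref{l:all} and (c), both are $\approx0$. Therefore
\begin{equation}\label{e:const}
\Delta_a(\lambda,\mu)\approx\Delta_a(\lambda_0,\mu_0)
\end{equation}
everywhere, as functions of four variables.

Suppose that $a$ is hyperbolic. Then
$$D(a\lambda_0,\lambda_0,\mu_0)=\varphi_r(a)-\Delta_a(\lambda_0,\mu_0).$$
By lemma \ref{l:euler}(3) and \eqref{e:pos}, this is non-negative on one open set of positions and non-positive on another. Each of the two sets accounts for a positive proportion of the pairs in a window. Together with \eqref{e:const}, this gives
$$\Delta_a(\lambda,\mu)\approx\varphi_r(a)\quad\text{everywhere.}$$

Now let $P$ be a fixed positive triple, with cuffs $a$, $b$ and $(ab)^{-1}$. By definition,
$$\Delta_{ab}(\lambda,\mu)=\Delta_a(b\lambda,\mu)+\Delta_b(\lambda,\mu).$$
It follows that $D_r(P)=\varphi_r(a)+\varphi_r(b)-\varphi_r(ab)\approx0$. This quantity does not depend on $\lambda$ and $\mu$, so it tends to $0$. This contradicts \eqref{e:norm}, and proves proposition \ref{p:cone} and theorem \ref{t:pants}. \qed

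\section{General lattices and trace fields}

\subsection{Proof of theorem \ref{t:all}}{\ }

We may assume that $\Lambda$ is the image of a subgroup of finite index in some $\cA^1$, containing $-1$. By proposition \ref{p:dense}, it suffices to find a Fuchsian representation into this subgroup under which a non-separating simple closed curve is hyperbolic at a place $w\neq v$. We can then take $m=h-1$, where $h$ is its genus. The required property passes to finite covers, so we are free to replace the group by a commensurable one.

If $A=M_2(K)$, use corollary \ref{c:large}. Otherwise let $w\in S\setminus\{v\}$ be a place where $A$ splits. Being hyperbolic at $w$ is a non-empty open condition in $\bG'$. So \eqref{e:count} and lemma \ref{l:euler} give a positive triple with a cuff which is hyperbolic at $w$. By theorem \ref{t:pants}, this cuff is a simple closed curve on a closed hyperbolic surface with holonomy in $\cA^1$. If it separates, pass to a double cover which is connected over both sides. Its lifts are then non-separating. \qed

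\subsection{Proof of corollary \ref{c:fields}}{\ }

Let $S$ be the set of archimedean places, and let $\cA$ be an order in $A$. Its elements have integral traces. If $A$ is ramified at every place of $S\setminus\{v\}$, then it is a division algebra, since $A\neq M_2(\dQ)$. In this case $\cA^1$ is a cocompact arithmetic Fuchsian group, and a torsion-free subgroup of finite index has the required invariants \cite{MR}.

Otherwise, the proofs of theorem \ref{t:all} and proposition \ref{p:dense} give a Fuchsian representation $\rho$ into $\cA^1$ and a non-separating simple closed curve $c$ such that $K[\rho(c)]$ is a field. This field splits at $v$. As in the proof of lemma \ref{l:twist}, with $v$ in the place of $w$, we can twist along $c$ by units which tend to infinity at $v$ and stay bounded at the other places. The twisted representations remain Fuchsian.

Let $c'$ meet $c$ once. Then $\tr\rho_u(c')^2$, the trace of the square of its image, tends to infinity at $v$ and stays bounded at the other archimedean places. So eventually its image under $v$ differs from its images under all other embeddings of $K$, and it generates $K$. The invariant trace field of the twisted group is then $K$. Its invariant quaternion algebra is a quaternion $K$-subalgebra of $A$, hence equal to $A$. \qed

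\end{document}
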